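\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\Thy}{Th}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Fact}[Th]{Fact}

\title{P-minimal structures have P-minimal theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the $p$-adic analogue of the theorem of Knight, Pillay and Steinhorn. If every definable subset of the line in an expansion of a $p$-adically closed field is semialgebraic, then the same is true in every elementarily equivalent structure. Over a finite extension of $\Q_p$ it is enough that infinite definable subsets of the line have interior and that the value group acquires no new subsets. These two conditions on a single structure therefore characterize dp-minimality.
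\end{abstract}
\maketitle

O-minimality is a condition on the definable subsets of the line in one structure. The subject rests on the theorem of Knight, Pillay and Steinhorn~\cite{KPS} that the condition then holds in all elementarily equivalent structures. The corresponding statement for weak o-minimality is false~\cite{MMS}. When Haskell and Macpherson~\cite{HM} introduced the $p$-adic version, they built this conclusion into the definition: a theory of expansions of $p$-adically closed fields is \emph{P-minimal} if every definable subset of the line is semialgebraic in \emph{every} model. The theory of P-minimal fields uses this stronger hypothesis throughout, by way of compactness. It is also what makes these fields dp-minimal~\cite{DGL}, and so brings them under the tame topology of Simon and Walsberg~\cite{SW}. As far as we know, it has been open since~\cite{HM} whether one structure suffices, even over $\Q_p$. We show that it does.

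Let $\cK$ be an arbitrary expansion of a $p$-adically closed field $K$. We prove the following.
\begin{enumerate}
\item If every definable subset of $K$ is semialgebraic, then $\Thy(\cK)$ is P-minimal (Theorem~\ref{th:main}).
\item If $K$ is a finite extension of $\Q_p$, then $\Thy(\cK)$ is P-minimal as soon as every infinite definable subset of $K$ has interior and every definable subset of the value group is Presburger. Together these two conditions are equivalent to dp-minimality (Theorem~\ref{th:local}).
\item If an expansion of a $\Z$-group defines no new subsets of the line, then neither does any elementarily equivalent structure (Proposition~\ref{prop:gamma}).
\end{enumerate}
The first condition in (2) is the axiom (\textbf{Inf}) of~\cite{SW}. There it is combined with dp-minimality in a saturated model, and it gives no description of definable open sets. By (2), over a local $p$-adic field with no new subsets of the value group, (\textbf{Inf}) in the standard model implies dp-minimality and describes every definable subset of the line, uniformly in families. Under the hypothesis of (1) or (2) the whole of P-minimal geometry becomes available. This includes dimension theory, generic continuity and the frontier inequality~\cite{CDL,SW}, clustered cell decomposition~\cite{CCL}, and generic differentiability~\cite{J:diff}. We do not assume definable Skolem functions, which P-minimal fields can lack~\cite{CN}.

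The closest earlier results assume something about the whole theory. Simon and Walsberg~\cite{SW2} showed that a dp-minimal expansion of $\Q_p$ defines no new subsets of $\Q_p$. And\'ujar Guerrero~\cite{AG} showed that an $\mathrm{NTP}_2$ expansion of $\Q_p$ has constructible open core. Cubides Kovacsics and Delon~\cite{CD} proved that P-minimal theories are definably complete and define no new subsets of $K\times\Gamma^m$; Section~\ref{sec:col} obtains what we need of this from one structure. For the group $\Z$, statement (3) follows from a theorem of Michaux and Villemaire~\cite{MV}, which we use. Our repeated choice of lexicographically extreme sets is in the spirit of their proof. The word ``prepared'' is borrowed from Hensel minimality~\cite{CHR}.

The o-minimal proof depends on connectedness, which is not available here. We replace it by counting. A definable family of unbounded complexity produces sets of exponentially small measure which accumulate at a point. The hypothesis on unary sets forces such sets to pass through $k$ arbitrary points of suitable balls, for every $k$. On the other hand we can arrange that there are only exponentially many of them. For large $k$ this is impossible.

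\section{Conventions and Assumptions}
Throughout $K$ is a $p$-adically closed field, that is, a field elementarily equivalent to a finite extension of $\Q_p$, and $\cK$ is an expansion of $K$. No saturation is assumed. We write $v$ for the valuation, $\cO$ for the valuation ring, $\pi$ for a uniformizer and $q$ for the size of the residue field. The value group $\Gamma$ is a $\Z$-group with least positive element $v(\pi)=1$. Elements of $\Z\subseteq\Gamma$ are \textbf{standard}. Definable sets are definable in $\cK$ with parameters, and their variables may range over $K$ and $\Gamma$. \textbf{Semialgebraic} sets are those definable with parameters in the pure field.

A \textbf{progression} of difference $n$, where $n$ is a positive standard integer, is a set $I\cap(\gamma+n\Gamma)$ with $I$ an interval whose endpoints lie in $\Gamma\cup\{\pm\infty\}$. It may be a single point. A subset of $\Gamma$ is \textbf{Presburger} if it is a finite union of progressions. A function $f$ from a subset of $\Gamma$ to $\Gamma$ is \textbf{piecewise linear} if its domain is a finite union of progressions on each of which $f(x)=sx+c$, with $s\in\Q$ and $c\in\Q\otimes\Gamma$.

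A family of subsets of $\Gamma$ is \textbf{uniform} if there are $n,k$ such that every member is a union of at most $k$ progressions of difference $n$. For fixed $n,k$ this is a first-order condition. A member with more than $ks$ elements then contains a set of the form $\{\gamma,\gamma+n,\ldots,\gamma+sn\}$. A finite union of uniform families is uniform.

We use the usual description of semialgebraic subsets of the line; see \cite{Denef,PR,CL}.

\begin{Fact}\label{fact:sa}
For each $N\geq1$ there is a semialgebraic map $\ac_N:K^\times\to(\cO/\pi^N\cO)^\times$ such that $v(y-x)\geq v(x)+N$ if and only if $v(y)=v(x)$ and $\ac_N(y)=\ac_N(x)$. A subset of $K$ is semialgebraic if and only if it is a finite union of points and sets of the form
$$\{x\neq c: v(x-c)\in P,\ \ac_N(x-c)=\lambda\}$$
with $P$ a progression. If $S\subseteq\Gamma$ and $v^{-1}(S)$ is semialgebraic then $S$ is Presburger.
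\end{Fact}

We consider three conditions on $\cK$.
\begin{enumerate}
\item (\textbf{SA}): every definable subset of $K$ is semialgebraic.
\item (\textbf{Inf}): every infinite definable subset of $K$ has nonempty interior.
\item (\textbf{Pres}): every definable subset of $\Gamma$ is Presburger.
\end{enumerate}
By Fact~\ref{fact:sa} the first implies the other two.

Under (\textbf{Pres}) every nonempty definable subset of $\Gamma$ which is bounded below has a least element, so induction is valid for definable properties. Order $\Gamma^m$ first by the maximum norm and then lexicographically. Every nonempty definable subset of $\Gamma^m$ has a least element for this order, and so we have definable choice in $\Gamma^m$. We order the definable subsets of $\Gamma^m$ by declaring $S<S'$ if the least element of the symmetric difference lies in $S'$. This is a linear order, and it is definable on each definable family.

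A \textbf{ball} is a set $B(x,\gamma)=\{y:v(y-x)\geq\gamma\}$ with $x\in\cO$ and $\gamma\geq0$. Thus all our balls lie in $\cO$. We call $\gamma$ the \textbf{level} of the ball. Its \textbf{children} are the $q$ balls of level $\gamma+1$ which it contains, and it is their \textbf{parent}. Given a nonempty finite set $\mathcal Y$ of pairwise disjoint balls, let $L(\mathcal Y)$ be the set of all $v(x-y)$ with $x,y$ in distinct members of $\mathcal Y$. Splitting $\mathcal Y$ at the least element of $L(\mathcal Y)$ and applying induction gives
\begin{equation}\label{eq:branch}
|L(\mathcal Y)|+1\leq|\mathcal Y|\leq q^{|L(\mathcal Y)|}.
\end{equation}

A \textbf{coloring} is a definable set $X\subseteq\cO\times\Gamma^m$. The \textbf{color} of $x\in\cO$ is the fiber $X_x\subseteq\Gamma^m$. For $\gamma\in\Gamma^m$ we put $X^\gamma=\{x:(x,\gamma)\in X\}$. A definable subset of $\cO$ is a coloring with $m=0$. A ball is \textbf{cut} by $X$ if it contains points of different colors, that is, if it is cut by some $X^\gamma$. Any ball containing a cut ball is cut. A point is \textbf{singular} if every ball containing it is cut.

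A set of balls is \textbf{prepared} by a finite set $C\subseteq K$ and $N\in\N$ if for each of its members $B(x,\gamma)$ there is a $c\in C$ with $v(x-c)\geq\gamma-N$. It then has at most $|C|q^N$ members of each level. By Fact~\ref{fact:sa} the set of balls cut by a semialgebraic set is prepared by some $C$ and $N$.

\smallskip
\noindent\textit{From now on we assume that $\cK$ satisfies \textup{(\textbf{Pres})}.}

\section{The Value Group}
This section concerns $\Gamma$ alone. We will apply the result to $\Gamma$ equipped with all relations definable in $\cK$.

\begin{Prop}\label{prop:gamma}
Let $\Gamma$ be an expansion of a $\Z$-group in which every definable subset of $\Gamma$ is Presburger. Then every definable function $\Gamma\to\Gamma$ is piecewise linear, and every definable family of subsets of $\Gamma$ indexed by $\Gamma^m$ is uniform.
\end{Prop}

Michaux and Villemaire~\cite{MV} proved that if $X\subseteq\N^m$ is not definable in $(\N,+)$, then $(\N,+,X)$ defines a subset of $\N$ which is not definable in $(\N,+)$. So if $\Gamma=\Z$ then every definable relation is definable in $(\Z,+,<)$, and the proposition follows from quantifier elimination. For the rest of this section we suppose that $\Gamma\neq\Z$ and fix a nonstandard $\omega>0$.

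A \textbf{segment} in $\Gamma^m$ is a set $\{z+jw:j\in\Gamma,\ 0\leq j\leq r\}$ with $0\neq w\in\Z^m$ and $r>0$ nonstandard. Every infinite definable subset of $\Gamma$ contains a segment. In particular a definable subset of $\Gamma$ is finite if all its elements are standard, or if any two of its elements differ by a nonstandard amount.

The first lemma is due to Belegradek, Verbovskiy and Wagner~\cite{BVW}. We include a short proof.

\begin{Lem}\label{lem:linear}
Every definable $f:\Gamma\to\Gamma$ is piecewise linear.
\end{Lem}

\begin{proof}
Let $\iota(x)$ be the least $r$ for which there is a $y$ with $0<y-x\leq r$ and $|f(y)-f(x)|\leq r$. Let $r>0$ be nonstandard. If $\{x:\iota(x)>r\}$ were infinite it would contain a segment of diameter at most $r$. The values of $f$ on this segment would differ pairwise by more than $r$, which is impossible. So $\{x:\iota(x)>r\}$ is finite. An infinite definable set of positive elements has infinitely many elements above some nonstandard $r>0$. Hence $\iota$ has finite image, and there is a standard $k$ such that $\iota\leq k$ outside a finite set.

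For $x$ outside this set let $T(x)$ be the least $y$ with $0<y-x\leq k$ and $|f(y)-f(x)|\leq k$. The functions $T(x)-x$ and $f(T(x))-f(x)$ take finitely many values, all standard. So there is a standard $M$ such that $\Gamma$ is the union of a finite set and finitely many intervals on which both functions depend only on $x$ modulo $M$. Work in such an interval, and ignore finitely many points at its right end. Given a class modulo $M$, there are standard $t<t'$ such that $T^{t'}(x)=T^t(x)+d$ on this class, where $d$ is a positive standard multiple of $M$. Since $T^{t}(x+d)=T^{t'}(x)$, and $f(T^t(x))-f(x)$ is constant on the class, we get
$$f(x+d)-f(x)=f(T^{t'}(x))-f(T^t(x)).$$
The right side is a standard constant. By induction $f$ is linear on each class modulo $d$ within the given class.
\end{proof}

\begin{Lem}\label{lem:period}
Let $\{R_c:c\in\Gamma^m\}$ be a definable family of subsets of $\Gamma$. There are only finitely many standard $k>0$ such that $R_c\cap[0,\lambda]=k\Gamma\cap[0,\lambda]$ for some $c$ and some nonstandard $\lambda>0$.
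\end{Lem}

\begin{proof}
For $k>0$ and $\lambda\geq0$ in $\Gamma$, say that $c$ realizes $(k,\lambda)$ if the set $R=R_c\cap[0,\lambda]$ contains $0$, contains $y+k$ whenever $y\in R$ and $y+k\leq\lambda$, and has no two elements at distance less than $k$. This is a definable condition, and it is preserved when $\lambda$ decreases. Let $\lambda(k)$ be the greatest $\lambda\leq\omega$ such that $(k,\lambda)$ is realized, or $-1$ if there is none.

Suppose that the lemma fails. Then $\lambda(k)$ is nonstandard for infinitely many standard $k$. Infinitely many of these lie in one progression on which $\lambda$ is linear. So there is a nonstandard $\omega'>0$ such that the definable set $J$ of $k$ for which $(k,\omega')$ is realized contains infinitely many standard integers. For $k\in J$ let $c(k)$ be the least realization and let $h(k)=\max(R_{c(k)}\cap[0,\omega'])$. Note that $h(k)>\omega'-k$.

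Take a progression $P\subseteq J$, of difference $d$ say, which contains infinitely many standard integers and on which $h(k)=sk+b$. Then $b$ is nonstandard. If $k\in J$ is nonstandard then $R_{c(k)}\cap[0,\omega']$ is finite, so it equals $\{0,k,\ldots,jk\}$ for a standard $j$. Choose a nonstandard $k$ with $k,k+d\in P$. There are standard $j,j'$ such that
$$(j-s)k=b=(j'-s)(k+d).$$
As $k$ is nonstandard this forces $j=j'$, then $j=s$, and then $b=0$, a contradiction.
\end{proof}

\begin{Cor}\label{cor:modulus}
If $\{S_c:c\in\Gamma^m\}$ is a definable family of subsets of $\Gamma$, then there is an $n$ such that every $S_c$ is a finite union of progressions of difference $n$.
\end{Cor}

\begin{proof}
Fix $c$ and divide $\Gamma$ into finitely many intervals on which $S_c$ is periodic. Let $k$ be the least period on one of the infinite intervals, and take $x$ and a nonstandard $\lambda>0$ such that $[x,x+2\lambda]$ lies in that interval. The set of $y$ such that
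$$x+i\in S_c\longleftrightarrow x+y+i\in S_c\quad\text{for all }i\in[0,\lambda]$$
agrees with $k\Gamma$ on $[0,\lambda]$. These sets form a definable family indexed by $(c,x,\lambda)$. By Lemma~\ref{lem:period} only finitely many $k$ occur. Let $n$ be a common multiple.
\end{proof}

\begin{Lem}\label{lem:unifin}
Let $Y\subseteq\Gamma^2$ be definable and suppose that each fiber $Y_a=\{y:(a,y)\in Y\}$ is finite. Then $|Y_a|$ is bounded.
\end{Lem}

\begin{proof}
The lines of slope $s=s_1/s_2\in\Q$, with $s_2>0$, are the sets $\ell_c=\{(a,y):s_2y-s_1a=c\}$ for $c\in\Gamma$. Call a line rich if it meets $Y$ in an infinite set. By Lemma~\ref{lem:linear}, applied to the least element of each fiber, every infinite definable subset of $Y$ meets some line in an infinite set. So it suffices to show that there are finitely many rich lines, as the rest of $Y$ is then finite.

We first fix $s$ and show that finitely many lines of slope $s$ are rich. Let $D_c$ be the projection of $Y\cap\ell_c$ to the first coordinate, and let $n$ be given by Corollary~\ref{cor:modulus} for the family of the $D_c$. For $D_c\neq\emptyset$ let $\lambda(c)$ be the greatest $\lambda\leq\omega$ such that $D_c$ contains a set $\{a+jn:0\leq j\leq\lambda\}$, and choose such an $a=\alpha(c)$ definably. Then $\ell_c$ is rich if and only if $\lambda(c)$ is nonstandard. If this holds for infinitely many $c$, then it holds for some $c_0$ in an infinite progression on which $\lambda$ and $\alpha$ are linear. There are infinitely many $c$ in this progression at standard distance from $c_0$. For these $c$ both $\lambda(c)-\lambda(c_0)$ and $\alpha(c)-\alpha(c_0)$ are standard. Infinitely many of them have $\alpha(c)$ in the same class modulo $n$, and the corresponding sets $D_c$ have a common point $a$. Then $Y_a$ is infinite, a contradiction.

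It remains to show that rich lines have finitely many slopes. Let $\ell_c$ be a rich line of slope $s$, and let $Y'$ be the result of removing from $Y$ all rich lines of slope $s$. Choose an interval $I$ of nonstandard length on which $D_c$ is periodic and nonempty, and on which $D_{c'}$ is periodic for every rich $\ell_{c'}$ of slope $s$. The function
$$\varphi(a)=\min\bigl(\{\omega\}\cup\{|s_2y-s_1a-c|:y\in Y'_a\}\bigr)$$
is nonnegative and piecewise linear. It does not take any value below $\omega$ infinitely often, since every line of slope $s$ meets $Y'$ in a finite set. After shrinking $I$ we may therefore suppose that $\varphi$ is bounded below on $I$ by a positive nonstandard element.

Take $z\in Y\cap\ell_c$ above the middle of $I$. For a small enough nonstandard $\rho>0$, the square $Q=z+[-2\rho,2\rho]^2$ lies above $I$, misses $Y'$, and misses every rich $\ell_{c'}$ with $c'-c$ nonstandard. Hence $Y\cap Q=Y_0\cap Q$, where $Y_0$ is a nonempty finite union of cosets of $\Gamma w$, the vector $w\in\Z^2$ has slope $s$, and each of the cosets has a point at standard distance from $z$. A translation preserving $Y_0$ preserves each of the finitely many lines of slope $s$ which meet $Y_0$. So these translations form a group $\Gamma w_0$ with $w_0=(k,l)\in\Z^2$, $k>0$ and $l=sk$. Put
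$$P_{z,\rho}=\{u\in[-\rho,\rho]^2:\ z'\in Y\leftrightarrow z'+u\in Y\text{ for all }z'\in z+[-\rho,\rho]^2\}.$$
If $u\in P_{z,\rho}$ then translation by $u$ sends each of the cosets making up $Y_0$ into $Y_0$, so it permutes them. Thus $P_{z,\rho}=\Gamma w_0\cap[-\rho,\rho]^2$. The two coordinate projections of $P_{z,\rho}$ agree with $k\Gamma$ and $|l|\Gamma$ on an interval $[0,\lambda]$ with $\lambda$ nonstandard. By Lemma~\ref{lem:period} there are only finitely many possibilities for $(k,l)$, and hence for $s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gamma}]
The first assertion is Lemma~\ref{lem:linear}. Let $X\subseteq\Gamma^2$ be definable and let $n$ be given by Corollary~\ref{cor:modulus} for its fibers. The set of $(a,y)$ such that exactly one of $y,y+n$ lies in $X_a$ has finite fibers. By Lemma~\ref{lem:unifin} their size is bounded. So the fibers of $X$ form a uniform family.

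Let $t$ be an element of an elementary extension $\Gamma^*$ of $\Gamma$. By definable choice, the set $\Gamma\langle t\rangle$ of values at $t$ of definable functions is an elementary substructure of $\Gamma^*$. Every definable subset of $\Gamma\langle t\rangle$ has the form $X_t$ with $X\subseteq\Gamma^2$ definable, so it is Presburger. Thus $\Gamma\langle t\rangle$ again satisfies the hypothesis of the proposition. If a family $\{S_c:c\in\Gamma^m\}$ were not uniform, compactness would give $c$ in an elementary extension with $S_c$ not Presburger. Adjoining the coordinates of $c$ one at a time gives a contradiction.
\end{proof}

\section{Colorings}\label{sec:col}
Both main theorems pass through the following property. We say that $\cK$ is \textbf{tame} if it satisfies (\textbf{Pres}) and every coloring satisfies:
\begin{enumerate}[(C1)]
\item there are finitely many singular points;
\item there are finitely many cut balls of each level;
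\item a ball which contains cut balls of arbitrarily large level contains a singular point.
\end{enumerate}
Given a coloring $X$ and a cut ball $B$, we let $\gamma(B)$ be the least $\gamma\in\Gamma^m$ such that $X^\gamma$ cuts $B$.

\begin{Prop}\label{prop:satame}
If $\cK$ satisfies \textup{(\textbf{SA})} then $\cK$ is tame.
\end{Prop}

\begin{proof}
Fix a coloring $X$. Let $\mathcal A$ be a definable set of pairwise disjoint cut balls. The union of the sets $B\cap X^{\gamma(B)}$, for $B\in\mathcal A$, is a definable subset of $K$ which cuts every member of $\mathcal A$. So $\mathcal A$ is prepared by some $C$ and $N$, and the number of its members of each level is bounded. This gives (C2).

If (C1) fails then the set of singular points contains a ball $B(c,\gamma)$, and all subballs of this ball are cut. Let $\mathcal A$ consist of the balls $B(x,\gamma+2j+1)$ with $j\geq0$ and $v(x-c)=\gamma+j$. They are pairwise disjoint, and for standard $j$ there are $(q-1)q^j$ of them of level $\gamma+2j+1$. This contradicts the previous paragraph.

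We prove (C3). Let $\cT$ be the set of balls which contain cut balls of arbitrarily large level. It is closed upwards. By (C2) each member of $\cT$ contains members of $\cT$ of every larger level. Suppose that $B_0\in\cT$ has level $\delta_0$ and contains no singular point. For $x\in B_0$ let $d(x)$ be the greatest level of a member of $\cT$ containing $x$.

For $B\in\cT$ of level $\delta$ with $B\subseteq B_0$, let $S(B)$ be the set of $\varepsilon\in[\delta_0,\delta)$ such that the ball of level $\varepsilon$ containing $B$ has a child outside $\cT$. Let $S_\delta$ be the greatest of the finitely many sets $S(B)$ with $B$ of level $\delta$. Since every such $B$ has descendants in $\cT$ at all larger levels, $S_\delta=S_{\delta'}\cap[\delta_0,\delta)$ for $\delta<\delta'$. Let $S$ be the union of the $S_\delta$, a definable subset of $\Gamma$.

The set $S$ is unbounded. Indeed, take $B$ of level $\delta$ with $S(B)=S_\delta$ and take $x\in B$. The ball $B(x,d(x))$ has a child outside $\cT$ and a child $B'$ in $\cT$. Then $S(B')$ extends $S_\delta$ and contains $d(x)\geq\delta$. As $S_{d(x)+1}\geq S(B')$, the set $S$ has an element $\geq\delta$.

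By (\textbf{Pres}) there is a standard $g>0$ such that $\delta,\delta+g\in S$ for arbitrarily large $\delta$. For each such $\delta$ there is a ball $B\in\cT$ of level $\delta$, contained in $B_0$, on which $d$ takes both values $\delta$ and $\delta+g$. This ball is cut by one of the $2g$ sets $\{x\in B_0:d(x)\equiv i \bmod 2g\}$. These sets are semialgebraic, so all such balls are prepared by a single pair $C,N$. Hence there is a $c\in C$ such that, for arbitrarily large $\delta$, the ball $B(c,\delta-N)$ contains a member of $\cT$ lying in $B_0$. So $c$ is a singular point of $B_0$, a contradiction.
\end{proof}

\begin{Prop}\label{prop:inftame}
If $K$ is a finite extension of $\Q_p$ and $\cK$ satisfies \textup{(\textbf{Inf})} and \textup{(\textbf{Pres})}, then $\cK$ is tame.
\end{Prop}

\begin{proof}
Conditions (C2) and (C3) follow from compactness of $\cO$. Suppose that (C1) fails for $X$. By (\textbf{Inf}) there is a ball $B_0$ all of whose subballs are cut.

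We may suppose that each $X^\gamma$ is clopen. To see this, replace the $X^\gamma$ by the sets
$$\{x:B(x,\delta)\cap X^\gamma\neq\emptyset\}\quad\text{and}\quad\{x:B(x,\delta)\not\subseteq X^\gamma\},\qquad\delta\geq0.$$
If $X^\gamma$ cuts $B$, then $B\cap X^\gamma$ or $B\setminus X^\gamma$ contains a ball by (\textbf{Inf}), so one of the new sets cuts $B$.

Let $D$ be the definable set of $x\in B_0$ such that $x\in X^{\gamma(B(x,\delta))}$ for all sufficiently large $\delta$. Given a ball $B_1\subseteq B_0$, choose inductively a maximal ball $B_{i+1}$ contained in $B_i\cap X^{\gamma(B_i)}$. If $B_{i+1}\subsetneq B\subseteq B_i$ then $X^{\gamma(B_i)}$ cuts $B$, and any set which cuts $B$ cuts $B_i$. So $\gamma(B)=\gamma(B_i)$. It follows that the point of $\bigcap_iB_i$ lies in $D$. The same construction with $B_i\setminus X^{\gamma(B_i)}$ gives a point of $B_1\setminus D$. Thus $D$ is dense and codense in $B_0$, which contradicts (\textbf{Inf}).
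\end{proof}

\smallskip
\noindent\textit{In Sections~\ref{sec:sparse} and~\ref{sec:bounds} we assume that $\cK$ is tame.}

\section{Sparse Sets}\label{sec:sparse}
In this section $\Gamma=\Z$, but $K$ need not be complete. We prove Proposition~\ref{prop:sparse}, the counting argument described in the introduction. A \textbf{box} is a product of balls, and a \textbf{cube} of level $\rho$ is a product of balls of level $\rho$. We let $\mu$ be the finitely additive measure on finite unions of boxes for which a ball of level $\gamma$ has measure $q^{-\gamma}$.

\begin{Lem}\label{lem:const}
Let $A\subseteq\cO^n$ be nonempty and definable and let $f:A\to\Z$ be definable. There is a cube $V$ which meets $A$ such that $f$ is constant on $A\cap V$.
\end{Lem}

\begin{proof}
It suffices to find a box, as we can then shrink it to a cube around a point of $A$. We use induction on $n$, the case $n=0$ being trivial. Let $A'$ be the projection of $A$ to $\cO^{n-1}$. Say that a ball $B$ is good for $a\in A'$ if it meets the fiber $A_a$ and $f(a,\cdot)$ is constant on $A_a\cap B$.

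Every $a\in A'$ has a good ball. Indeed, regard the graph of $f(a,\cdot)$ as a coloring. If some point of $A_a$ is nonsingular, take an uncut ball around it. Otherwise $A_a$ is finite by (C1), and we take a ball which isolates one of its points.

The least level of a good ball is a definable function of $a$. By induction it is constant on $A'\cap V'$ for some box $V'$ meeting $A'$. Enumerate the finitely many balls of this level. Applying induction twice more and shrinking $V'$, we may suppose that the first good ball $B$ in the enumeration, and the value of $f(a,\cdot)$ on $A_a\cap B$, do not depend on $a\in A'\cap V'$. Take $V=V'\times B$.
\end{proof}

\begin{Prop}\label{prop:sparse}
Let $\Theta\subseteq\cO^n\times\N$ be definable and let $\{Z_{c,s}:(c,s)\in\Theta\}$ be a definable family of subsets of $\cO$. Suppose that there are an integer $g>0$ and real numbers $\kappa>0$ and $0<\theta<1$ such that, for all $(c,s)\in\Theta$:
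\begin{enumerate}
\item $Z_{c,s}$ is a finite union of balls and $\mu(Z_{c,s})\leq\kappa\theta^s$;
\item $Z_{c,s}$ has an element of valuation $jg$ for each $0\leq j\leq s$.
\end{enumerate}
Then $s$ is bounded on $\Theta$.
\end{Prop}

\begin{proof}
Suppose not, and put $\Theta_s=\{c:(c,s)\in\Theta\}$. By (\textbf{Pres}) there is an infinite progression $I_0\subseteq\N$ such that $\Theta_s\neq\emptyset$ for $s\in I_0$.

We first make the family small. For $s\in I_0$ let $H(s)$ be the least $H\geq 0$ such that some $Z_{c,s}$ is a union of balls of level $H$. Discard from $\Theta_s$ all $c$ for which $Z_{c,s}$ is not a union of balls of level $H(s)$. For fixed $s$ the map $c\mapsto Z_{c,s}$ now takes finitely many values, so by Lemma~\ref{lem:const} it is constant on $\Theta_s\cap V$ for some cube $V$ meeting $\Theta_s$. Let $\rho(s)$ be the least level of such a cube. Discard from $\Theta_s$ all $c$ which do not lie in such a cube of level $\rho(s)$. These operations are definable uniformly in $s$, and they leave $\Theta_s$ nonempty. Put $\cZ_s=\{Z_{c,s}:c\in\Theta_s\}$, so that $|\cZ_s|\leq q^{n\rho(s)}$. The function $\rho$ is piecewise linear by Proposition~\ref{prop:gamma}. Hence there is a constant $D$ such that
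\begin{equation}\label{eq:few}
|\cZ_s|\leq q^{Ds}\quad\text{for all large }s\in I_0.
\end{equation}

We claim that for every $k$ there are a box $U\subseteq\cO^k$ and an infinite progression $I\subseteq I_0$ such that
\begin{equation}\label{eq:cover}
U\subseteq\bigcup_{Z\in\cZ_s}Z^k\quad\text{for all }s\in I.
\end{equation}
This is clear for $k=0$. Suppose that we have $U$ and $I$ for $k$. For $r\in U$ and $s\in I$ let $W_{r,s}$ be the union of all $Z\in\cZ_s$ with $r\in Z^k$. There is at least one such $Z$, so $W_{r,s}$ satisfies (2).

Fix $r\in U$ and color $x\in\cO$ by $\{s\in I:x\in W_{r,s}\}$. By (C1) there is a $j$ such that no singular point has valuation $jg$. By (C3) the set $\{x:v(x)=jg\}$ is a finite union of uncut balls. For each $s\in I$ with $s\geq j$ the set $W_{r,s}$ meets one of these balls, and therefore contains it. So there is a ball $B$ for which
$$S(r,B)=\{s\in I:B\subseteq W_{r,s}\}$$
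is infinite. This set is Presburger. Hence there are $s_0\in S(r,B)$ and $d>0$ such that $s+d\in S(r,B)$ whenever $s\in S(r,B)$ and $s\geq s_0$. In this situation we say that $(B,s_0,d)$ works for $r$. This is a definable relation between $r,B,s_0$ and $d$.

Let $t(r)$ be the least $t$ such that some triple $(B,s_0,d)$ works for $r$, with $s_0$, $d$ and the level of $B$ all at most $t$. By Lemma~\ref{lem:const} we may shrink $U$ so that $t$ is constant on $U$. Only finitely many triples are then in question. By Lemma~\ref{lem:const} again we may shrink $U$ so that one triple $(B,s_0,d)$ works for every $r\in U$. Now $U\times B$ and $s_0+d\N$ satisfy \eqref{eq:cover} for $k+1$. This proves the claim.

Choose $k$ with $q^D\theta^k<1$ and take $U,I$ as in the claim. By \eqref{eq:few}, \eqref{eq:cover} and (1),
$$0<\mu(U)\leq\kappa^k(q^D\theta^k)^s\quad\text{for all large }s\in I.$$
The right side tends to zero, a contradiction.
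\end{proof}

\section{Uniform Bounds}\label{sec:bounds}
The value group is again arbitrary. We prove the following two statements for all $n$, by a joint induction.
\begin{itemize}
\item[$(\mathrm A_n)$] For all $m$, every definable family of subsets of $\Gamma$ indexed by $\cO^n\times\Gamma^m$ is uniform.
\item[$(\mathrm B_n)$] For every definable family of colorings indexed by $\cO^n$ there is an $M\in\N$ such that each member cuts at most $M$ balls of each level.
\end{itemize}
Proposition~\ref{prop:gamma} gives $(\mathrm A_0)$.

\begin{Lem}\label{lem:BtoA}
$(\mathrm A_n)$ and $(\mathrm B_n)$ together imply $(\mathrm A_{n+1})$.
\end{Lem}

\begin{proof}
Let $\{S_{a,b,\gamma}\}$ be a definable family of subsets of $\Gamma$, with $a\in\cO^n$, $b\in\cO$ and $\gamma\in\Gamma^m$. For each $a$, color $b$ by $\{(\gamma,y):y\in S_{a,b,\gamma}\}$. Let $M\geq1$ be given by $(\mathrm B_n)$.

Each point is singular or lies in a maximal uncut ball. There are at most $M$ singular points, and at most $qM$ maximal uncut balls of each level $\delta$. For $i\leq qM$, the $i$th smallest color taken on the maximal uncut balls of level $\delta$ is definable uniformly in $(a,\delta)$. The $i$th smallest color taken on the singular points is definable uniformly in $a$. Every $S_{a,b,\gamma}$ is the fiber over $\gamma$ of one of these colors. So our family is contained in a finite union of definable families indexed by $\cO^n\times\Gamma^{m+1}$. Apply $(\mathrm A_n)$.
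\end{proof}

The other half of the induction is short if $\Gamma\neq\Z$. When $\Gamma=\Z$ it rests on the next lemma.

\begin{Lem}\label{lem:finite}
Suppose that $\Gamma=\Z$ and that $(\mathrm A_n)$ holds. Let $\{Y_{a,\delta}:a\in\cO^n,\ \delta\geq1\}$ be a definable family such that $Y_{a,\delta}$ is a union of balls of level $\delta$ and contains no ball of level $\delta-1$. Then the number of balls of level $\delta$ in $Y_{a,\delta}$ is bounded independently of $a$ and $\delta$.
\end{Lem}

\begin{proof}
Write $Y$ for $Y_{a,\delta}$. Say that $Y$ is $R$-dense in a ball $B$ of level $\gamma$ if $\gamma+R\leq\delta$ and $Y$ meets every subball of $B$ of level $\gamma+R$. When applying Proposition~\ref{prop:sparse} we code $\delta$ as the valuation of a further parameter from $\cO$.

\smallskip
\noindent\textit{Step 1: there is an $R\geq1$ such that no $Y$ is $R$-dense in any ball.}
Suppose not. Let $s\in\N$ and put $j=sv(p)+1$. When $\delta\geq j$, call $x,y\in Y$ equivalent if
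$$x+h\in Y\longleftrightarrow y+h\in Y\quad\text{for all }h\in\pi^{\delta-j}\cO.$$
There are at most $t=2^{q^j}$ classes, and each is a union of balls of level $\delta$.

We show that each class $F$ has relative measure at most $p^{-s}$ in every ball of level at most $\delta-j$. It suffices to consider $B=B(x,\delta-j)$ with $x\in F$. Let $G$ be the group of $h\in\pi^{\delta-j}\cO$ such that $Y\cap B$ is invariant under translation by $h$. Then $F\cap B\subseteq x+G$. The group $G$ contains $\pi^\delta\cO$. It does not contain $\pi^{\delta-1}\cO=p^s\pi^{\delta-j}\cO$, since $Y$ does not contain $B(x,\delta-1)$. So the finite $p$-group $\pi^{\delta-j}\cO/G$ is not annihilated by $p^s$, and its order exceeds $p^s$, as required.

Choose $Y$ which is $(t(s+1)+j)$-dense in a ball $B_0$. There are then a class $F$ and a ball $B\subseteq B_0$, of some level $\gamma\leq\delta-j$, such that $F$ meets every subball of $B$ of level $\gamma+s+1$. Otherwise we could descend from $B_0$ by $s+1$ levels at a time, avoiding one more class at each stage. After at most $t$ stages we would reach a ball disjoint from $Y$, contrary to density. Take $x_0\in B$ and $u\in\cO$ with $v(u)=\gamma$. The set
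$$Z=\{z\in\cO:x_0+uz\in F\}$$
has elements of each valuation $0,\ldots,s$.

Now consider the family of all sets of this form. It is indexed by $a,\delta,s,x_0,u$ and a point of $F$, subject to the conditions that $v(u)\leq\delta-j$ and that $Z$ has elements of each valuation $0,\ldots,s$. The family is definable, each member is a finite union of balls of measure at most $p^{-s}$, and every $s$ occurs. This contradicts Proposition~\ref{prop:sparse}.

\smallskip
\noindent\textit{Step 2: conclusion.}
Suppose that the lemma fails. Call a ball of level less than $\delta$ branching if at least two of its children meet $Y$. Let $L$ be the set of levels of branching balls. For $y\in Y$ let $L(y)$ be the set of levels of branching balls which contain $y$. By \eqref{eq:branch}, $|L|$ is unbounded as $(a,\delta)$ varies.

For $\gamma\in L$ let $L_\gamma$ be the least of the finitely many sets $L(y)\cap[0,\gamma)$ with $y\in Y$ and $\gamma\in L(y)$. Thus some branching ball of level $\gamma$ is strictly contained in exactly $|L_\gamma|$ branching balls. At most $1+q+\cdots+q^i$ branching balls are strictly contained in $i$ or fewer branching balls. Hence $|L_\gamma|$ is unbounded as $(a,\delta,\gamma)$ varies. The family of the $L_\gamma$ is indexed by $\cO^n\times\Gamma^2$, so it is uniform by $(\mathrm A_n)$. It follows that there is a $g>0$ such that, for every $s$, there are $a,\delta$, a point $y\in Y$ and $u\in\cO$ with
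\begin{equation}\label{eq:comb}
v(u),\ v(u)+g,\ \ldots,\ v(u)+sg\in L(y).
\end{equation}

Consider the definable family of sets $Z=\{z\in\cO:y+uz\in Y\}$, indexed by the tuples $(a,\delta,y,u,s)$ satisfying \eqref{eq:comb}. Each $Z$ is a finite union of balls and has elements of valuation $0,g,\ldots,sg$. By Step~1, every ball of level $\gamma\leq\delta-R$ has a subball of level $\gamma+R$ which misses $Y$. Since $\delta-v(u)>s$, we get
$$\mu(Z)\leq(1-q^{-R})^{\lfloor s/R\rfloor}.$$
This again contradicts Proposition~\ref{prop:sparse}.
\end{proof}

\begin{Lem}\label{lem:AtoB}
$(\mathrm A_n)$ implies $(\mathrm B_n)$.
\end{Lem}

\begin{proof}
Let $\{X_a:a\in\cO^n\}$ be a definable family of colorings.

Suppose first that $\Gamma\neq\Z$. Let $\mathcal Y_{a,\delta}$ be the set of balls of level $\delta$ cut by $X_a$. It is finite by (C2), so $L(\mathcal Y_{a,\delta})$ is finite. By $(\mathrm A_n)$ the sets $L(\mathcal Y_{a,\delta})$ form a uniform family, of difference $g$ say. If $(\mathrm B_n)$ fails then their sizes are unbounded by \eqref{eq:branch}. Consider the definable set of $\lambda\geq 0$ such that some $L(\mathcal Y_{a,\delta})$ contains a set $\{\gamma+jg:0\leq j\leq\lambda\}$. It contains $\N$, so by (\textbf{Pres}) it contains a nonstandard element. Then some $L(\mathcal Y_{a,\delta})$ is infinite, a contradiction.

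Now suppose that $\Gamma=\Z$. Fix $a$. Let $c_\delta$ be the number of cut balls of level $\delta$, and let $u_\delta$ be the number of uncut balls of level $\delta$ whose parent is cut. Let $Y_{a,\delta}$ be the union of those balls of the latter kind whose color is least among the uncut children of their parent. It contains at least $u_\delta/q$ balls of level $\delta$. It contains no ball of level $\delta-1$, since the children of a cut ball cannot all be uncut and of the same color. By Lemma~\ref{lem:finite} there is an $M$, independent of $a$ and $\delta$, with $u_\delta\leq M$.

We have $c_{\delta+1}=qc_\delta-u_{\delta+1}$, and hence $c_{\delta+1}-M\geq q(c_\delta-M)$. So if $c_\delta>M$ for some $\delta$, then $q^{-\delta}c_\delta$ does not tend to zero. Let $E$ be the finite set of singular points. For each $\gamma$, (C3) shows that all cut balls of sufficiently large level lie in the balls of level $\gamma$ which meet $E$. Therefore $\limsup_\delta q^{-\delta}c_\delta\leq|E|q^{-\gamma}$ for every $\gamma$. We conclude that $c_\delta\leq M$ for all $\delta$.
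\end{proof}

Lemmas~\ref{lem:BtoA} and~\ref{lem:AtoB} now give:

\begin{Prop}\label{prop:AB}
$(\mathrm A_n)$ and $(\mathrm B_n)$ hold for all $n$.
\end{Prop}

\section{P-minimality}
In this last section we turn the bounds of Proposition~\ref{prop:AB} into a uniform description of definable subsets of the line.

\begin{Prop}\label{prop:final}
If $\cK$ is tame then $\Thy(\cK)$ is P-minimal.
\end{Prop}

\begin{proof}
It suffices to show that for each definable family of subsets of $K$ there are finitely many formulas $\psi(x,z)$ in the language of rings such that every member is defined by an instance of one of them. For a family defined without parameters this is a first-order statement, so it passes to all models of the theory. A set $X\subseteq K$ is determined by $X\cap\cO$ and $X^{-1}\cap\cO$, and every parameter is a quotient of two elements of $\cO$. So we need only consider a definable family $\{X_a:a\in\cO^n\}$ of subsets of $\cO$. Let $M\geq 1$ be given by $(\mathrm B_n)$.

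For $\ell\geq0$ let $\cT_{a,\ell}$ be the set of balls $B(x,\gamma)$ which contain a ball of level $\gamma+\ell$ cut by $X_a$. It is closed upwards. Let $P_{a,\ell}$ be the set of levels of balls having at least two children in $\cT_{a,\ell}$. By $(\mathrm A_n)$ there are $k,g$ such that each $P_{a,\ell}$ is a union of at most $k$ progressions of difference $g$. Fix $\ell=Mg$.

Suppose that $P_{a,\ell}$ contains $\gamma,\gamma+g,\ldots,\gamma+Mg$, and let $\mathcal Y$ be the set of cut balls of level $\gamma+Mg+1$. Each member of $\cT_{a,\ell}$ whose level lies between $\gamma+1$ and $\gamma+Mg+1$ contains a member of $\mathcal Y$. So these $M+1$ levels all belong to $L(\mathcal Y)$. By \eqref{eq:branch} we get $|\mathcal Y|>M$, a contradiction. Hence $|P_{a,\ell}|\leq kM$. By \eqref{eq:branch} again, $\cT_{a,\ell}$ has at most $q^{kM}$ minimal members.

Let $C$ consist of $0$, the singular points of $X_a$, and one point from each minimal member of $\cT_{a,\ell}$. Then $|C|\leq1+M+q^{kM}$. By (C3) every member of $\cT_{a,\ell}$ contains a singular point or a minimal member, so it meets $C$. If $B(x,\gamma)$ is cut and $\gamma\geq\ell$, then $B(x,\gamma-\ell)\in\cT_{a,\ell}$. As $0\in C$, it follows that the set of all cut balls is prepared by $C$ and $\ell$.

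Let $x\in\cO\setminus C$ and choose $c\in C$ with $v(x-c)$ maximal. Then the ball
$$B(x,v(x-c)+\ell+1)=\{y:v(y-c)=v(x-c),\ \ac_{\ell+1}(y-c)=\ac_{\ell+1}(x-c)\}$$
is not cut. For $c\in\cO$ and $\lambda\in(\cO/\pi^{\ell+1}\cO)^\times$, let $S_{a,c,\lambda}$ be the set of $\gamma\geq0$ such that $X_a$ contains every $y$ with $v(y-c)=\gamma$ and $\ac_{\ell+1}(y-c)=\lambda$. We have shown that
$$X_a=(X_a\cap C)\cup\bigcup_{c\in C}\bigcup_\lambda\{y\neq c:v(y-c)\in S_{a,c,\lambda},\ \ac_{\ell+1}(y-c)=\lambda\}.$$
By $(\mathrm A_{n+1})$ the sets $S_{a,c,\lambda}$ form a uniform family. So $X_a$ is a union of a bounded number of points and sets as in Fact~\ref{fact:sa}, where $N=\ell+1$ and the difference of the progressions does not depend on $a$. Finitely many formulas in the language of rings suffice to define all such unions.
\end{proof}

Recall that (\textbf{SA}) implies (\textbf{Pres}). Propositions~\ref{prop:satame} and~\ref{prop:final} therefore give the main theorem.

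\begin{Th}\label{th:main}
Let $\cK$ be an expansion of a $p$-adically closed field $K$ in which every definable subset of $K$ is semialgebraic. Then $\Thy(\cK)$ is P-minimal.
\end{Th}

\begin{Th}\label{th:local}
Let $\cK$ be any expansion of a finite extension $K$ of $\Q_p$. The following are equivalent:
\begin{enumerate}
\item $\cK$ satisfies \textup{(\textbf{Inf})} and \textup{(\textbf{Pres})};
\item every definable subset of $K$ is semialgebraic;
\item $\Thy(\cK)$ is P-minimal;
\item $\Thy(\cK)$ is dp-minimal.
\end{enumerate}
\end{Th}

\begin{proof}
Propositions~\ref{prop:inftame} and~\ref{prop:final} show that (1) implies (3). By definition (3) implies (2), and (2) implies (1) by Fact~\ref{fact:sa}. The remaining implications are known. P-minimal theories are dp-minimal~\cite{DGL}, so (3) implies (4). Assume (4). A dp-minimal expansion of a field which is not strongly minimal has a unique nondiscrete definable field topology, and it satisfies (\textbf{Inf}) for this topology~\cite{J:top}. Here that topology is the valuation topology. The structure induced on $\Gamma$ is a dp-minimal expansion of $(\Z,+,<)$, and such an expansion defines no new sets~\cite{ADHMS}. So (4) implies (1).
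\end{proof}

The implication from (1) to (2) uses the completeness of $K$ in an essential way. Let $K$ be the field of algebraic numbers in $\Q_p$, let $t\in\Z_p$ be transcendental, and let $X=\{x\in K:v(x-t)\in2\Z\}$. By Shelah's theorem on externally definable sets~\cite{Sh}, every set definable in $(K,X)$ is the trace of a semialgebraic set in an elementary extension of $K$. It follows from Fact~\ref{fact:sa} that $(K,X)$ satisfies (\textbf{Inf}) and (\textbf{Pres}). But $X$ cuts the trace on $K$ of every ball around $t$, and these balls are not prepared by any finite subset of $K$. So $X$ is not semialgebraic.

\end{document}
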